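\documentclass[aps,pre,onecolumn,amsmath,amssymb,amsfonts]{revtex4}
\usepackage{bm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}

\begin{document}

\title{Clusters and voids in the stationary measure of weakly dissipative random flows: the exact spectrum of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stationary measure of a chaotic random flow with a compressible component of small strength $\epsilon$. Its statistics was predicted to be log-normal to leading order. We determine its multifractal structure exactly, at finite $\epsilon$, for a single realization of the flow and in any dimension. The moments of the mass in a small ball are found for positive and negative orders up to a constant times $1/\epsilon$. We prove that their exponent is differentiable and that its Legendre transform gives the Hausdorff dimension of the set of points with a given singularity, both in the clusters and in the voids. Uniform hyperbolicity is not assumed. The log-normal law follows for orders much smaller than $1/\epsilon$, and we derive the law that replaces it at orders comparable to $1/\epsilon$.
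\end{abstract}

\maketitle

\section{Introduction}

A dynamical system in a finite volume transports mass along its trajectories. An incompressible flow keeps the uniform distribution unchanged. A weakly dissipative flow,
\begin{equation}
\dot{\bm x}=\bm u(t,\bm x)+\epsilon\bm v(t,\bm x),\qquad \nabla\cdot\bm u=0,
\end{equation}
gathers mass in some places and removes it from others, and in the long run produces a singular measure $\mu$. This measure is described by the mass $m_l(x)$ of the ball $B(x,l)$, or by the coarse-grained density $n_l=m_l/|B(x,l)|$.

Fouxon \cite{Fouxon} argued that, to leading order in $\epsilon$, the moments of $n_l$ and the generalized dimensions \cite{HP} are
\begin{equation}
\langle n_l^\alpha\rangle\propto l^{-C_{KY}\alpha(\alpha-1)},\qquad D(\alpha)=d-C_{KY}\alpha, \label{old}
\end{equation}
where $C_{KY}$ is the Kaplan-Yorke codimension \cite{KY}. The argument follows a ball backward in time until it becomes a long filament, and then equates the mass of the filament to its volume. This step needs justification, since the filament is much thinner than any scale on which the density is uniform. High orders $\alpha$ are excluded there.

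For random flows, Le Jan \cite{LeJan} studied the stationary measure in the isotropic case, and Ledrappier and Young \cite{LY} proved the Kaplan-Yorke formula, which concerns $\alpha=1$. Baxendale and Stroock \cite{BS} related the motion of pairs, which governs the ensemble average at $\alpha=2$, to a moment Lyapunov exponent. The closest work on other orders is that of Bec, Gaw\c{e}dzki and Horvai \cite{BGH}. By a scaling argument they expressed the ensemble-averaged exponents through large deviations of the stretching rates. They also stated the expectation that a Legendre transform gives the dimensions of the sets of constant local dimension. This relation, the multifractal formalism \cite{Halsey}, is a theorem for cascades \cite{Barral} and for uniformly expanding conformal random maps \cite{MSU}. A chaotic random flow is not conformal and in general is not uniformly hyperbolic. We know of no proof of the formalism for such a flow, or of a rigorous determination of its negative moments.

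In this work we prove the formalism and find the moments for weakly dissipative renewing flows. The results hold for almost every realization, so the average is the spatial one, as in \cite{Fouxon}. The main step is a two-sided estimate for the mass of a filament of arbitrary thinness. It rests on the mixing of pairs of trajectories, a tool that goes back to Dolgopyat, Kaloshin and Koralov \cite{DKK}. We also use the method of auxiliary measures of Brown, Michon and Peyri\`ere \cite{BMP}, and Heurteaux's idea \cite{Heurteaux} that approximate multiplicativity forces a differentiable spectrum.

\section{The flow and its spectrum of singularities}

The flow takes place on the torus $\mathbb T^d$ of unit volume, $d\ge2$. On the time interval $[-n,-n+1)$ the fields are $\bm u(t+n,\bm x;\omega_n)$ and $\bm v(t+n,\bm x;\omega_n)$. The $\omega_n$ are independent random vectors with a common compactly supported density. The fields are smooth in $\bm x$ and $\omega$, with derivatives that are bounded and piecewise continuous in time. Let $g_n$ carry a point from time $-n+1$ back to time $-n$, and put
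\begin{equation}
G_{k,n}=g_n\circ\dots\circ g_{k+1},\quad J_{k,n}=\det DG_{k,n},\quad G_n=G_{0,n},\quad J_n=J_{0,n}.
\end{equation}
A density that is uniform at time $-n$ equals $J_n$ at time zero. The stationary measure is the weak limit $\mu=\lim J_n\,dx$, whose existence is proved below. We write $\E$ for the average over the flow and $\F_k$ for the $\sigma$-algebra of $\omega_1,\dots,\omega_k$.

We make three assumptions. All of them concern only the incompressible flow, $\epsilon=0$.

(A1) The exponent $\lambda=\lim n^{-1}\E\int\ln\|DG_n\|dx$ is positive.

(A2) For $x\ne y$, the law of $(G_nx,G_ny)$ tends to the uniform law in total variation.

(A3) For each $x$ and unit vector $e$, there is an $n$ for which the law of $(G_nx,DG_ne/|DG_ne|)$ on $\mathbb T^d\times S^{d-1}$ is not singular.

For example, $g_n$ can be the maps of Pierrehumbert's sine flow with random phases in $d=2$ \cite{BCG}, or of the randomized ABC flow in $d=3$ \cite{CN}. Those papers prove a positive exponent and geometric ergodicity of the two-point and projective chains, the latter with an absolutely continuous minorization. The perturbation $\bm v$ is arbitrary.

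Define the pressure by
\begin{equation}
P(\xi)=\lim_{n\to\infty}\frac1n\ln\int J_n^{\,\xi_1/\epsilon}\,\|DG_n\|^{-\xi_2}dx,\qquad \xi=(\xi_1,\xi_2). \label{P}
\end{equation}
Let ${\cal E}(h)$ be the set of points $x$ with $\lim_{l\to0}\ln m_l(x)/\ln l=h$. The density diverges on this set if $h<d$ and vanishes if $h>d$. Finally, let $S_n=\partial_\epsilon\ln J_n|_{\epsilon=0}$. This is minus the time integral of $\nabla\cdot\bm v$ along an incompressible trajectory.

\medskip
\noindent{\bf Main result.} {\it Under (A1)--(A3) there is $c_0>0$ such that the following holds for all sufficiently small $\epsilon>0$.

(a) For $|\xi_1|,|\xi_2|\le c_0$ the limit (\ref{P}) exists almost surely, is nonrandom and is continuously differentiable. For $|\alpha|<c_0/\epsilon$ the equation
\begin{equation}
P(\epsilon\alpha,\kappa)=0 \label{root}
\end{equation}
has exactly one root $\kappa(\alpha)$ in $(-c_0,c_0)$. It is convex and continuously differentiable in $\alpha$.

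(b) For each such $\alpha$, almost surely, the Hausdorff and packing dimensions satisfy
\begin{equation}
\dim_H{\cal E}(h)=\dim_P{\cal E}(h)=d+\kappa(\alpha)-\alpha\kappa'(\alpha),\qquad h=d-\kappa'(\alpha). \label{formalism}
\end{equation}

(c) Almost surely, for all such $\alpha$,
\begin{equation}
\lim_{l\to0}\frac{\ln\int n_l^\alpha dx}{\ln(1/l)}=\lim_{l\to0}\frac{\ln\int n_l^{\alpha-1}d\mu}{\ln(1/l)}=\kappa(\alpha). \label{moments}
\end{equation}
Thus $D(\alpha)=d-\kappa(\alpha)/(\alpha-1)$ for $\alpha\neq1$.

(d) The limit $E(0)=\lim n^{-1}\E\int S_n^2dx$ exists, and
\begin{equation}
\kappa(\alpha)=\epsilon^2\alpha(\alpha-1)\left[\frac{E(0)}{2\lambda}+o(1)\right]\quad\mbox{as}\quad\epsilon(1+|\alpha|)\to0. \label{lognormal}
\end{equation}}

Equation (\ref{root}) is the single-realization counterpart of the relation proposed in \cite{BGH}. Below, $C$ denotes constants that may change from line to line. Outside Sec.~\ref{ball} they do not depend on $\epsilon$, $\xi$ or the number of steps. We write $\pi(\phi)=\int\phi\,d\pi$, and $a=e^{\pm b}a'$ means $|\ln(a/a')|\le b$.

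\section{Construction of the measure and self-averaging on filaments}

We need estimates for a class of weights that includes the density. Call positive continuous random functions $W_0,W_1,\dots$ {\it admissible} if $W_k$ depends only on $\omega_{k+1},\omega_{k+2},\dots$, if $W_k=1$ for $k\ge n$ with some nonrandom $n$, and if
\begin{equation}
W_k=e^{\pm\delta}\,W_{k+1}\circ g_{k+1}.
\end{equation}
Here $\delta$ is small, but no smaller than $\epsilon$ or $\sup|\ln J_1|$. Examples are $W_k=1$ and $W_k=J_{k,n}$. Since $\int W_k=e^{\pm2\delta}\int W_{k+1}$, the normalized weights $\rho_k=W_k/\int W_kdx$ obey
\begin{equation}
\rho_k=e^{\pm4\delta i}J_{k,k+i}\;\rho_{k+i}\circ G_{k,k+i}. \label{rec}
\end{equation}

One fact transfers the assumptions to $\epsilon>0$. Suppose a point of a manifold depends smoothly on finitely many $\omega_i$ and on parameters $z$. Then its law contains a component that converges in total variation, as $z\to z_0$, to the absolutely continuous part of the law at $z_0$. Indeed, by Sard's theorem that part is the image of the noise restricted to the regular points of the map at $z_0$. Approximate the restricted noise density in $L^1$ by a continuous function compactly supported among these points. By the implicit function theorem, the image of this function depends continuously on $z$ in $L^1$, which proves the fact.

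\subsection{Directions}

Apply this fact to (A3), with $z=(\epsilon,x,e)$. A component with bounded density remains such a component at later times. By compactness there are therefore $r_1$ and $p_0>0$ such that, for small $\epsilon$ and all $(x,e)$, the law of position and direction after $r_1$ steps has a component of mass $p_0$ and density at most $C$.

Let $R_{k,n}(x,e)=\|DG_{k,n}(x)\|/|DG_{k,n}(x)e|\ge1$. We claim that for small $\beta$ and $\delta$,
\begin{equation}
\E\left[\rho_0(x)R_{0,n}(x,e)^\beta\right]\le C. \label{dir}
\end{equation}
Put $a_k=\sup_{x,e}\E[\rho_k(x)R_{k,n}(x,e)^\beta]$. Removing the first $r_1$ steps changes $R$ by a bounded factor and changes $\rho$ according to (\ref{rec}). For any matrix $A$ and $\beta\le1/2$ we have $\int(\|A\|/|Ae|)^\beta de\le C$. Since also $\int\rho_kdx=1$, the component with bounded density contributes at most $C$. Hence
\[
a_k\le e^{C(\delta+\beta)}\left[C+(1-p_0)a_{k+r_1}\right].
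\]
The coefficient of $a_{k+r_1}$ is below one for small $\beta$ and $\delta$, and $a_k\le C$ for $n-r_1<k\le n$. This gives (\ref{dir}).

\subsection{Pairs}

Let $\Delta_n$ be the total variation distance in (A2). By the fact above it is upper semicontinuous in $(\epsilon,x,y)$. At $\epsilon=0$ it decreases with $n$, because the uniform law is stationary. By Dini's theorem the convergence in (A2) is uniform away from the diagonal. In particular, the law of one point converges uniformly.

Still at $\epsilon=0$, subadditivity gives $\E\int\ln\|DG_n\|dx\ge n\lambda$. Discarding a large fixed number $k$ of initial steps, we get $\E\ln\|DG_n(x)\|\ge(n-k)\lambda/2-Ck$ for all $x$. Equation (\ref{dir}) with $W=1$ gives $\E\ln R_{0,n}\le C$. So there is an $n_0$ with $\E\ln|DG_{n_0}(x)e|\ge1$ for all $x,e$. Fix $\beta\le1/2$ so small that (\ref{dir}) holds and $\E|DG_{n_0}(x)e|^{-2\beta}\le1-\beta$. Define
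\[
\Theta(x,y)=\max(1,|x-y|^{-\beta}),\qquad\|\psi\|_\Theta=\sup|\psi|/\Theta,\qquad I(\pi)=\iint\Theta\,d\pi\,d\pi .
\]
For close pairs and small $\epsilon$, $n_0$ steps reduce $\E\Theta^2$ by a factor $1-\beta/2$. For other pairs it stays bounded. Thus $\E\Theta^2(G_nx,G_ny)\le C\theta^{2n}\Theta^2(x,y)+C$ with $\theta<1$. If $|\psi|\le\Theta$, the Cauchy-Schwarz inequality gives
\[
\left|\E\psi(G_nx,G_ny)-\iint\psi\right|\le C\min\left(\theta^n\Theta+1,\ \Delta_n^{1/2}\Theta\right).
\]
Use the first bound where $\Theta$ exceeds a large constant and the second on the remaining compact set. For some fixed $n=r$ and all small $\epsilon$, the left side is then at most $\Theta/8$. Since $J_r=1+O(\epsilon)$, the operator $Q\psi=\E[J_r(x)J_r(y)\psi(G_rx,G_ry)]$ satisfies
\begin{equation}
\left\|Q\psi-\iint\psi\right\|_\Theta\le\tfrac14\|\psi\|_\Theta,\qquad\iint Q\psi=\iint\psi . \label{gap}
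\end{equation}
The second relation is a change of variables. With $r$ large enough, the one-point operator $Q_1\phi=\E[J_r\,\phi\circ G_r]$ satisfies the same two relations in the supremum norm.

\subsection{Self-averaging}

We now show that for some $c_1>0$, any admissible weights and any nonrandom probability measure $\pi$,
\begin{equation}
\E\exp\left(\frac{c_1}{\delta}\,|\ln\pi(\rho_0)|\right)\le CI(\pi). \label{self}
\end{equation}
The right side is finite even for the arc length on a smooth curve.

The function $b_k(x,y)=\E\rho_k(x)\rho_k(y)$ has unit integral, and $b_k\le e^{8\delta r}Qb_{k+r}$ by (\ref{rec}). For small $\delta$, (\ref{gap}) gives $\|b_k\|_\Theta\le2+\|b_{k+r}\|_\Theta/2$. As $b_k=1$ for $k\ge n$, we have $\|b_k\|_\Theta\le4$ for all $k$. Put
\[
X_k=\pi(J_k\,\rho_k\circ G_k),\qquad Y_k=\pi(J_k),\qquad U_k=\rho_k-J_{k,k+1}\,\rho_{k+1}\circ g_{k+1}.
\]
Then $X_k-X_{k+1}=\pi(J_k\,U_k\circ G_k)$. The function $U_k$ is independent of $\F_k$, has zero integral, and obeys $|U_k|\le C\delta\rho_k$. So $\E U_k(x)U_k(y)$ has zero integral and norm at most $C\delta^2$. Iterating (\ref{gap}),
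\begin{equation}
\E(X_k-X_{k+1})^2\le C\delta^24^{-k/r}I(\pi). \label{incr}
\end{equation}
The same holds for $Y_k$, which is the case $W=1$. Since $X_k=Y_k$ for $k\ge n$, summation gives the same bound for $\E(X_k-Y_k)^2$.

Now $Y_k=e^{\pm\delta k}$. By Chebyshev's inequality, $|X_k/Y_k-1|\le\delta$ except with probability $C2^{-k/r}I(\pi)$. In that case (\ref{rec}) gives $|\ln X_0|\le(5k+2)\delta$. As $X_0=\pi(\rho_0)$, summing this tail bound over $k$ proves (\ref{self}).

By (\ref{incr}), $\pi(J_n)$ converges almost surely if $I(\pi)<\infty$. Taking a countable dense family of continuous densities for $\pi$, we obtain the limit $\mu$. Equation (\ref{dir}) gives $\E J_n(x)\le C$, so a given sphere almost surely carries no mass. Thus $\mu(B)=\lim|G_nB|$ for a given ball $B$.

Let $\pi$ be the uniform distribution on $G_kB$, so that $|G_nB|/|G_kB|=\pi(J_{k,n})$. Apply (\ref{self}) from time $k$ on, with $\delta=C\epsilon$, and use Fatou's lemma. For some $c_2>0$,
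\begin{equation}
\E\left[\exp\left(\frac{c_2}{\epsilon}\left|\ln\frac{\mu(B)}{|G_kB|}\right|\right)\Big|\,\F_k\right]\le CI(\pi). \label{filament}
\end{equation}
This is the precise sense in which the mass of a filament equals its volume. It controls both an excess and a deficit of mass.

\section{The pressure and the absence of phase transitions}

\subsection{Existence of the pressure}

Put
\[
\Phi_{k,n}=(\epsilon^{-1}\ln J_{k,n},\,-\ln\|DG_{k,n}\|),\qquad W_{k,n}=e^{\xi\cdot\Phi_{k,n}},\qquad Z_{k,n}=\int W_{k,n}dx .
\]
At $\epsilon=0$ the first component is defined by continuity, and this section covers that case too. For fixed $n$ the weights are admissible, with $\delta=C(\epsilon+|\xi|)$. We take $\xi$ so small that $|\xi_2|\le\beta$ and $c_1/\delta\ge4$.

A hat will mean that $\|DG\|$ is replaced by $|DGe|$ and that integrals extend over $(x,e)$. Then $\hat\Phi$ is additive along the motion of $(x,e)$, and $\hat W=WR^{\xi_2}$. The ratio $\hat Z/Z$ lies between two positive constants.

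Divide time into $j$ consecutive blocks, each with its own parameter $\xi^{(i)}$, and let $Z_i$ be the integral of the $i$th block weight. Let $\Z$ be the integral of the product of the block weights taken along the trajectory, all with hats or all without. We claim that for every $p<\infty$,
\begin{equation}
\Big\|\ln\Z-\sum_{i\le j}\ln Z_i\Big\|_{L^p}\le C_p\,j. \label{product}
\end{equation}

Truncate the product at time $n$, normalize it to a probability measure, and let $\pi_n$ be the resulting distribution of $G_nx$. Then $\pi_{n+r}$ is at most $e^{C\delta}$ times the image of $\pi_n$ under $G_{n,n+r}$. Equation (\ref{gap}) with $\psi=\Theta$ gives $\E I(\pi_{n+r})\le\E I(\pi_n)/2+C$. Hence
\begin{equation}
\E I(\pi_n)\le C. \label{energy}
\end{equation}
Appending a block at time $n$ multiplies $\Z$ by $Z_i\,\pi_n(\rho)$, where the normalized block weight $\rho$ is independent of $\pi_n$. By (\ref{self}) and (\ref{energy}), $\ln\pi_n(\rho)$ is bounded in every $L^p$.

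With hats, the factor is $Z_i\,\hat\pi_n(\rho R^{\xi_2})$, where $\hat\pi_n$ is the joint distribution of position and direction. Both quantities $\hat\pi_n(\rho R^{\pm\xi_2})$ have bounded expectation by (\ref{dir}), and their product is at least $\pi_n(\rho)^2$. So their logarithms are also bounded in every $L^p$. This proves (\ref{product}).

With two blocks and hats, (\ref{product}) shows that $F_n=\E\ln Z_{0,n}$ obeys $|F_{n+k}-F_n-F_k|\le C$. By Fekete's lemma there is a function $P$, convex by H\"older's inequality, with
\begin{equation}
|F_n(\xi)-nP(\xi)|\le C. \label{fekete}
\end{equation}

Now let the $i$th block end at $k_i=i^2$. The variables $\ln Z_i$ are independent and bounded by $Ci$. Hoeffding's inequality, (\ref{product}) and (\ref{fekete}) give, for all $\eta>0$ and $p$,
\begin{equation}
\Pr\Big\{\Big|\ln\Z-\sum_{i\le j}(k_i-k_{i-1})P(\xi^{(i)})\Big|>\eta j^2\Big\}\le C_{p,\eta}\,j^{-p}. \label{LD}
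\end{equation}
The same holds with $\sum\ln Z_i$ in place of $\ln\Z$. Take hats and equal parameters. The Borel-Cantelli lemma gives the limit (\ref{P}) along the squares, and hence along all $n$. By convexity the convergence holds for all $\xi$ at once.

\subsection{Differentiability}

Suppose $P$ is not differentiable at $\xi$. Then there are a unit vector $\zeta$ and $\gamma>0$ such that
\[
P(\xi+s\zeta)+P(\xi-s\zeta)-2P(\xi)\ge\gamma s
\]
for small $s>0$. Let $N$ be a power of two, and let $\hat\nu$ be the probability measure on $(x,e)$ proportional to $\hat W_{0,N}$. For a dyadic time interval $T\subset(0,N]$ with halves $T'$ and $T''$ of length $n$, put
\[
D_T=\zeta\cdot(\hat\Phi_{T'}-\hat\Phi_{T''})/n,\qquad |D_T|\le C.
\]
Apply (\ref{product}) and (\ref{fekete}) to the four blocks cut out by $T'$ and $T''$, with parameters $\xi$, $\xi+K\zeta/n$, $\xi-K\zeta/n$, $\xi$. For fixed $K$ and large $n$ we obtain
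\[
\E\ln\hat\nu(e^{KD_T})\ge\gamma K-C.
\]
Choose $K$ so that the right side is at least one. Since $\ln\hat\nu(e^{KD_T})\le C_K\hat\nu(|D_T|)$, there is $c>0$ with $\E\hat\nu(D_T^2)\ge c$ for all $T$ above a fixed length.

On the other hand, $|T|^{1/2}D_T/2$ are the Haar coefficients of the bounded sequence of one-step increments of $\zeta\cdot\hat\Phi$. Bessel's inequality gives $\sum_T|T|D_T^2\le CN$ on every trajectory. But each dyadic scale above the fixed length contributes at least $cN$ to the average of this sum. For large $N$ this is a contradiction. So $P$ is differentiable and, being convex, continuously differentiable.

\subsection{The exponent $\kappa$}

When differentiable convex functions converge to a differentiable limit, their gradients converge locally uniformly (\cite{Rock}, Theorem 25.7). Thus $\nabla P=\lim\nabla F_n/n$. At $\epsilon=0$, $\xi=0$ this equals $(0,-\lambda)$, since $\int J_ndx=1$ implies $\int S_ndx=0$. The constant in (\ref{fekete}) is uniform, so $P$ is continuous in $\epsilon$. Therefore
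\begin{equation}
\nabla P\to(0,-\lambda)\quad\mbox{as}\quad(\epsilon,\xi)\to0. \label{grad}
\end{equation}

Choose $c_0\le c_2$ so small that, for small $\epsilon$, all of the above holds near the square $|\xi_1|,|\xi_2|\le c_0$, and $\partial_2P\le-\lambda/2$, $|\partial_1P|\le\lambda/4$ there. Since $P(0)=0$, Eq.~(\ref{root}) has a unique root, with $|\kappa|\le\epsilon|\alpha|/2$. The root is continuously differentiable by the implicit function theorem, and convex because the set $\{P\le0\}$ is convex. This proves (a).

\section{Statistics of mass in a small ball}\label{ball}

In this section $\epsilon$ and $\alpha$ are fixed, and constants may depend on them. We keep the blocks $k_i=i^2$. Their slow growth makes a bounded error per block negligible: $C^j=e^{o(k_j)}$.

\subsection{The pre-image of a ball}

Let $A_i(x)$ be the derivative of the $i$th block map at $G_{k_{i-1}}x$. For $\xi=(\epsilon\alpha,s)$ define
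\[
\sigma_j=\prod_{i\le j}\|A_i\|,\qquad\W_j=J_{k_j}^\alpha\sigma_j^{-s},\qquad\Z_j=\int\W_jdx,\qquad\Pi_j=\prod_{i\le j}Z_i .
\]
Thus $\W_j$ is the product of the block weights. Choose $\Lambda\ge2$ so that $\Lambda^i$ bounds the first two derivatives of the $i$th block map, the inverse of its derivative, and the gradient of its log-Jacobian. Put $\Gamma=4\Lambda^2$ and suppose that
\begin{equation}
l\,\sigma_{i-1}(x)\le\Gamma^{-i},\qquad1\le i\le j. \label{small}
\end{equation}

We lift the maps to $\mathbb R^d$ and argue by induction. Suppose $G_{k_{i-1}}B(x,l)$ lies within $2^{i-1}l\sigma_{i-1}$ of $G_{k_{i-1}}x$. On the ball of that radius, the derivative of the next block map differs from $A_i$ by at most $\Lambda^{-i}/2\le\|A_i^{-1}\|^{-1}/2$, and its log-Jacobian differs from the central value by at most $1/2$. A separation vector $w$ is therefore mapped to within $|A_iw|/2$ of $A_iw$, which continues the induction. The final radius is $2^jl\sigma_j\le1/4$, so distances in the lift are distances on the torus.

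We conclude that for $y,z\in B=B(x,l)$,
\begin{equation}
\frac{J_{k_j}(y)}{J_{k_j}(x)},\ \frac{\sigma_j(y)}{\sigma_j(x)}\in[2^{-j},2^j],\qquad|G_{k_j}y-G_{k_j}z|\ge\frac{|y-z|\,\sigma_j(x)}{2^j\prod_{i\le j}R_i}. \label{dist}
\end{equation}
Here $R_i=\|A_i(x)\|/|A_i(x)e_i|$, and $e_i$ is the unit vector along the lifted separation $G_{k_{i-1}}y-G_{k_{i-1}}z$.

Whether or not (\ref{small}) holds, define
\[
H_j(x,l)=\frac1{|B|^2}\iint_{B\times B}\Big(\frac{l}{|y-z|}\prod_{i\le j}R_i\Big)^\beta dy\,dz .
\]
The vector $e_i$ is known before the $i$th block begins. So we can average over the blocks one at a time with (\ref{dir}), starting from the last, and find
\begin{equation}
\E\left[H_j(x,l)\,\W_j(x)/\Pi_j\right]\le C^j. \label{H}
\end{equation}

Under (\ref{small}), let $\pi$ be the image under $G_{k_j}$ of a probability measure on $B$ with density at most $C^j/|B|$. Then (\ref{dist}) gives
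\begin{equation}
I(\pi)\le C^j(l\sigma_j)^{-\beta}H_j(x,l). \label{I}
\end{equation}
By (\ref{dist}), this applies to the measures proportional to $J_{k_j}dx$ or $\W_jdx$ on any ball in $B$ of radius at least $l/4$. The image of the first of these is the uniform distribution that enters (\ref{filament}).

\subsection{Upper bounds}

Take $s\in(\kappa(\alpha),c_0)$. Then $P(\xi)<0$, and (\ref{LD}) gives $\Pi_j\le\Xi e^{-\gamma j^2}$ for all $j$, with $\gamma>0$ and an almost surely finite $\Xi$. Applying (\ref{LD}) at $(0,c_0/2)$ similarly gives $\sum_j\int\sigma_j^{-c_0/2}dx<\infty$. So $\sigma_j(x)\to\infty$ for almost every $x$.

For $l<1/\Gamma$, let $\tau(x)$ be the largest $j$ for which (\ref{small}) holds. The event $\tau=j$ belongs to $\F_{k_j}$, and on it $\Gamma^{-j-1}<l\sigma_j\le1$. Write $M_j=\mu(B)/|G_{k_j}B|$. On this event (\ref{dist}), (\ref{filament}) and (\ref{I}) give, for either sign of $\alpha$,
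\[
n_l^\alpha(x)\le C^jl^{-s}\,\W_j(x)M_j^\alpha,\qquad\E[M_j^\alpha|\F_{k_j}]\le C^jH_j(x,l).
\]
Therefore
\[
l^s\int n_l^\alpha dx\le\Xi\sum_jC^je^{-\gamma j^2}\int_{\tau=j}\frac{\W_j}{\Pi_j}M_j^\alpha\,dx .
\]
By (\ref{H}), the expectation of the sum is bounded uniformly in $l$. Along $l=2^{-i}$ the sum is thus eventually below $i^2$, almost surely. Monotonicity of $m_l$ covers the other radii. Letting $s\downarrow\kappa$,
\begin{equation}
\int n_l^\alpha dx\le l^{-\kappa(\alpha)-o(1)}. \label{upper}
\end{equation}

For $|x-y|<l/2$ we have
\begin{equation}
m_{l/2}(x)\le m_l(y)\le m_{2l}(x). \label{sandwich}
\end{equation}
Averaging over $x\in B(y,l/2)$ and using Fubini's theorem gives $\int n_l^{\alpha-1}d\mu\le C\int(n_{l/2}^\alpha+n_{2l}^\alpha)dx$. So (\ref{upper}) holds for the second integral in (\ref{moments}) as well.

Put $a=\kappa'(\alpha)$ and $f=d+\kappa-\alpha a$. For $\eta>0$, the set ${\cal E}(d-a)$ is a countable union of sets on which $l^{-a+\eta}\le n_l\le l^{-a-\eta}$ for all $l$ below a common threshold. By (\ref{sandwich}) and (\ref{upper}), the $l/2$-neighborhood of such a set has volume at most $l^{\alpha a-\kappa-O(\eta)}$. Its upper box dimension is at most $f+O(\eta)$. Hence $\dim_P{\cal E}(d-a)\le f$.

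\subsection{A measure carried by points of given singularity}

Now take $s=\kappa(\alpha)$, so that $P(\xi)=0$. Write $\nabla P(\xi)=(A/\epsilon,-L)$. Then $L>0$, and differentiating (\ref{root}) gives $a=A/L$. Let $\nu_j=\W_jdx/\Z_j$.

Fix $j$ and put $k=k_j$. For a nonempty open set $U$, let $\pi$ be the image of $\nu_j$ under $G_k$, and $\pi^U$ the image of $\nu_j$ conditioned on $U$. For $j'>j$,
\[
\nu_{j'}(U)=\nu_j(U)\,\pi^U(\rho)/\pi(\rho),
\]
where $\rho$ is the normalized product of the block weights $j+1,\dots,j'$. This weight is admissible from time $k$ on. Since $c_1/\delta\ge4$, Eq.~(\ref{self}) and the Cauchy-Schwarz inequality give
\begin{equation}
\E[\nu_{j'}(U)^2|\F_k]\le C\nu_j(U)^2\,[I(\pi^U)I(\pi)]^{1/2}. \label{second}
\end{equation}

The $\nu_j$ are bounded in the Hilbert space of square-integrable random elements of the Sobolev space $H^{-d}(\mathbb T^d)$. By Mazur's lemma, a sequence of convex combinations of their tails converges almost surely to a random probability measure $\nu$. By convexity and Fatou's lemma, (\ref{second}) holds with $\nu$ in place of $\nu_{j'}$.

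Fix a small $\eta>0$ and put $l=l_j=e^{-(L+2\eta)k}$. Call $x$ {\it good} at stage $j$ if
\begin{equation}
|\ln J_k(x)-Ak|\le\eta k,\qquad\max_{i\le j}|\ln\sigma_i(x)-Lk_i|\le\eta k,\qquad H_j(x,4l)\le e^{\eta k}. \label{good}
\end{equation}
We claim that the expected $\nu_j$-measure of the other points is $O(j^{-p})$ for every $p$.

Shift the parameter to $\xi+b\zeta$ in the first $i$ blocks, where $\zeta$ is a coordinate vector of either sign and $b>0$ is small. This gives an exponential moment of $\ln J_{k_i}$ or $\ln\sigma_i$ under $\nu_j$, as a ratio of two integrals $\Z$. By (\ref{LD}) and differentiability, outside an event of probability $O(j^{-p})$ the logarithm of this moment is at most $bk_i\,\zeta\cdot\nabla P+b\eta'k$. Here $\eta'>0$ can be made arbitrarily small by the choice of $b$. Markov's inequality shows that the first two conditions fail on sets of measure $e^{-ck}$, with $c>0$.

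For the third condition, write $\nu_j(H_j)=(\Pi_j/\Z_j)\int H_j\W_j\,dx/\Pi_j$. By (\ref{LD}) and (\ref{H}), each of the two factors is below $e^{\eta k/4}$ outside an event of probability $O(j^{-p})$. Markov's inequality completes the proof of the claim.

Cover the torus by open balls $B$ of radius $l$ centered on a grid, so that the concentric balls $B'$ of radius $3l$ have bounded overlap. Call $B$ good if it contains a good point. Let $U$ be the union of the other balls. It is an $\F_k$-measurable choice among finitely many open sets, so (\ref{second}) applies to it. Using $I(\pi^U)\le I(\pi)/\nu_j(U)^2$ and (\ref{energy}),
\[
\E\nu(U)\le C\,\E[\nu_j(U)I(\pi)]^{1/2}\le C[\E\nu_j(U)]^{1/2}.
\]
The set $U$ contains no good points, so this is summable in $j$.

Next consider a good ball with a good point $x$. Then $B'\subset B(x,4l)$. For large $j$, (\ref{good}) implies (\ref{small}) at radius $4l$, and also $l\sigma_j\ge e^{-3\eta k}$. By (\ref{I}), the uniform distributions on $G_kB$ and $G_kB'$ and the measure $\pi^{B'}$ all have $I\le e^{3\eta k}$. By (\ref{energy}), almost surely $I(\pi)\le e^{\eta k}$ for all large $j$, and we restrict to this $\F_k$-measurable event. Then (\ref{second}) reads
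\[
\E[\nu(B')^2|\F_k]\le Ce^{2\eta k}\nu_j(B')^2 .
\]
Call the good ball {\it exceptional} unless
\begin{equation}
\mu(B)=e^{\pm7\eta k}|G_kB|,\qquad\mu(B')=e^{\pm7\eta k}|G_kB'|,\qquad\nu(B')\le e^{3\eta k}\nu_j(B'). \label{regular}
\end{equation}
By (\ref{filament}) and the last second-moment bound, a ball is exceptional with conditional probability at most $Ce^{-4\eta k}$. By the Cauchy-Schwarz inequality,
\[
\E[\nu(B')\,\bm1_{B\ {\rm exceptional}}\,|\F_k]\le Ce^{-\eta k}\nu_j(B').
\]
The sum over the good balls is at most $Ce^{-\eta k}$.

By the Borel-Cantelli lemma, almost surely $\nu$-almost every $y$ lies in a good, non-exceptional ball $B$ for all large $j$. We have $B\subset B(y,2l)\subset B'$, and $\ln\Z_j=o(k)$ by (\ref{LD}). Equations (\ref{dist}), (\ref{good}) and (\ref{regular}) then give
\[
\ln n_{2l}(y)=Ak+O(\eta k),\qquad\nu(B(y,2l))\le l^d\exp[(\alpha A-\kappa L)k+O(\eta k)].
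\]
Since $\ln l_{j+1}/\ln l_j\to1$, monotonicity extends these estimates to all small radii. Letting $\eta\to0$ along a sequence, we find for $\nu$-almost every $y$
\begin{equation}
\lim_{l\to0}\frac{\ln n_l(y)}{\ln(1/l)}=a,\qquad\liminf_{l\to0}\frac{\ln\nu(B(y,l))}{\ln l}\ge f. \label{local}
\end{equation}
Thus $\nu$ is carried by ${\cal E}(d-a)$, and the mass distribution principle gives $\dim_H{\cal E}(d-a)\ge f$. This proves (b).

By Egorov's theorem, (\ref{local}) holds uniformly on a set of positive $\nu$-measure. A maximal $l$-separated subset of this set has at least $l^{-f+o(1)}$ points. The balls of radius $l/2$ around them are disjoint. Each has mass $l^{d-a+o(1)}$, and $n_l=l^{-a+o(1)}$ throughout it by (\ref{sandwich}). Both integrals in (\ref{moments}) are therefore at least $l^{d-f-\alpha a+o(1)}=l^{-\kappa+o(1)}$.

Together with (\ref{upper}), this proves (\ref{moments}) for each $\alpha$. The logarithms of both integrals are convex in $\alpha$, so convergence on a countable dense set gives convergence for all $\alpha$. This proves (c).

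\section{The log-normal limit and the high orders}

\subsection{The log-normal limit}

Take $\xi=(\epsilon\alpha,0)$ and $\delta=C\epsilon(1+|\alpha|)$. We first improve the error in (\ref{fekete}) to $O(\delta^2)$. The weights $J^\alpha$ are exactly multiplicative, so
\[
F_{n+k}-F_n-F_k=\E\chi,\qquad\chi=\ln\pi_n(\rho),
\]
where $\rho$ is the normalized weight of the last $k$ steps. By (\ref{self}) and (\ref{energy}), $\E(e^\chi-1-\chi)=O(\delta^2)$. By independence,
\[
\E e^\chi-1=\int(\E\rho-1)\,(d\,\E\pi_n-dx).
\]

Equation (\ref{rec}) gives $\E\rho_i=e^{\pm4\delta r}Q_1\E\rho_{i+r}$. The one-point version of (\ref{gap}) then yields
\[
\|\E\rho_i-1\|_\infty\le\tfrac12\|\E\rho_{i+r}-1\|_\infty+C\delta,
\]
so $\|\E\rho-1\|_\infty\le C\delta$. Likewise $\E\pi_{n+r}=e^{\pm C\delta}Q_1^*\E\pi_n$. The adjoint $Q_1^*$ preserves $dx$ and contracts measures of zero total mass by a factor $1/4$. So $\E\pi_n$ is within $C\delta$ of $dx$ in total variation. Hence $\E\chi=O(\delta^2)$, and $|F_n-nP|\le C\delta^2$.

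For fixed $n$ we have $\ln J_n=\epsilon S_n+O(\epsilon^2)$. Conservation of mass, $\int J_ndx=1$, gives $\int\ln J_n\,dx=-(\epsilon^2/2)\int S_n^2dx+O(\epsilon^3)$. Expanding $\ln\int J_n^\alpha dx$ to second order, we obtain
\[
\left|P(\epsilon\alpha,0)-\frac{\epsilon^2\alpha(\alpha-1)}{2n}\,\E\int S_n^2dx\right|\le\frac{C\delta^2}{n}+C_n\delta^3 .
\]
Taking $\alpha=2$ and $\epsilon\to0$ shows that $n^{-1}\E\int S_n^2dx$ is a Cauchy sequence, so $E(0)$ exists. Letting first $\delta\to0$ and then $n\to\infty$,
\[
P(\epsilon\alpha,0)=\tfrac12\epsilon^2\alpha(\alpha-1)E(0)+o(\delta^2).
\]

Outside $[-1,2]$ the error is $o(\epsilon^2)|\alpha(\alpha-1)|$. The same is true on $[-1,2]$. Indeed, there the derivatives of the convex functions $\epsilon^{-2}P(\epsilon\alpha,0)$ converge uniformly, and the functions vanish at $\alpha=0$ and $\alpha=1$. Finally, (\ref{grad}) and the mean value theorem give $\kappa=P(\epsilon\alpha,0)/(\lambda+o(1))$. This proves (d).

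At $\alpha=1$, where $\kappa=0$, the relation $\nabla P=\lim\nabla F_n/n$ gives
\[
\kappa'(1)=\lim_{n\to\infty}\frac{\E\int J_n\ln J_n\,dx}{\E\int J_n\ln\|DG_n\|\,dx}=\frac{\sum_i\lambda_i^+}{\lambda_d^+}=C_{KY}.
\]
The second equality is the change of variables $y=G_nx$. The $\lambda_i^+$ are the forward Lyapunov exponents averaged over uniformly distributed initial points. The information dimension $d-\kappa'(1)$ is thus exactly the Kaplan-Yorke dimension, in agreement with \cite{LY}.

If $E(0)>0$, then (\ref{lognormal}) is Eq.~(\ref{old}), with a relative error in the exponent that vanishes uniformly as $\epsilon(1+|\alpha|)\to0$. For fixed $\alpha$, (\ref{formalism}) becomes
\begin{equation}
h=d-C_{KY}(2\alpha-1)+o(\epsilon^2),\qquad\dim_H{\cal E}(h)=d-C_{KY}\alpha^2+o(\epsilon^2).
\end{equation}
The top of this parabola describes points typical for the volume. Negative $\alpha$ describe the exceptional points where the density vanishes faster still. The condition $E(0)>0$ holds, for example, if $\bm v$ carries an independent centered amplitude on each interval and $S_1$ is not almost surely zero. The cross terms then vanish, and $E(0)=\E\int S_1^2dx$.

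\subsection{Orders comparable to $1/\epsilon$}

The pressure is continuous at $\epsilon=0$. So for fixed $|b|<c_0$ the exponent $\kappa(b/\epsilon)$ tends to the root $K(b)$ of
\begin{equation}
\lim_{n\to\infty}\frac1n\ln\int e^{bS_n}\|DG_n\|^{-K}dx=0, \label{cross}
\end{equation}
where the trajectories are those of the incompressible flow. The derivatives converge by convexity. The corresponding singularities have
\begin{equation}
h=d-\epsilon K'(b)+o(\epsilon),\qquad\dim_H{\cal E}(h)=d+K(b)-bK'(b)+o(1).
\end{equation}
By (\ref{lognormal}), $K(b)=[E(0)/2\lambda+o(1)]b^2$ at small $b$. Thus, when $E(0)>0$, the range covered by (\ref{formalism}) includes sets whose codimension stays finite as the dissipation vanishes. On these sets the spectrum is given by the joint large deviations of compression and stretching in (\ref{cross}).

\section{Summary}

We proved that the stationary measure of a weakly dissipative renewing flow obeys the multifractal formalism for almost every realization. The dimensions of the sets of given singularity and the moments of both signs are determined, at finite $\epsilon$, by the root of Eq.~(\ref{root}). There is no phase transition for $|\alpha|<c_0/\epsilon$. The log-normal law of \cite{Fouxon} is the limit $\epsilon(1+|\alpha|)\to0$ of this result, and Eq.~(\ref{cross}) continues it to high orders.

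The proofs use the independence of successive time intervals. They do not cover the time-independent flows also considered in \cite{Fouxon}, or flows with long memory. The exceptional set of realizations in (\ref{formalism}) may depend on $\alpha$, and we have not determined the spectrum beyond $|\alpha|=c_0/\epsilon$.

\end{document}
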